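\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vol}{{\rm vol}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dV}{\,d{\rm V}}

\begin{document}

\title[Guth's conjecture in dimension three]{Lower Bounds for the Volume of Balls without Curvature Bounds: Guth's Conjecture in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Guth's conjecture on the volume of balls in dimension $3$. If a Riemannian metric on a closed hyperbolic $3$-manifold has less volume than the hyperbolic metric, then for every $r>0$ its universal cover contains a ball of radius $r$ with more volume than the hyperbolic ball of radius $r$. The proof goes through a sharp isoperimetric inequality which holds in every conformal class.
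\end{abstract}

\maketitle

\section{Introduction}

The classical lower bounds for the volume of a geodesic ball come from upper bounds for the curvature. By the Bishop--G\"unter inequality (see \cite{Chavel}), if an $n$-dimensional Riemannian manifold $(M,g)$ has sectional curvatures at most $\kappa$, then the volume of the ball of radius $r$ centered at $x$ satisfies
\begin{equation}\label{BG}
{\rm V}_M(x,r)\geq {\rm V}_{\mathbb{M}^n_\kappa}(r)\quad\text{for}\quad r\leq\min\{{\rm inj}(x),\pi/\sqrt\kappa\}.
\end{equation}
Here $\mathbb{M}^n_\kappa$ is the simply connected space form of curvature $\kappa$, and $\pi/\sqrt\kappa=\infty$ if $\kappa\le0$. Gimeno \cite{Gimeno} applied the Gauss--Bonnet Theorem to geodesic spheres and found that for $n=3$ the hypothesis ${\rm Ric}\leq2\kappa$ is enough. Both results need a pointwise curvature bound, and both stop at the injectivity radius.

When $M$ is closed and carries a hyperbolic metric $g_0$, one expects a bound for the total volume to replace both restrictions. Let $g$ be a metric on $M$ with
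$$
\vol(M,g)<\vol(M,g_0),
$$
and let $\widetilde M$ be the universal cover, with the lift of $g$. Besson, Courtois and Gallot \cite{BCG} proved that the volume of balls in $\widetilde M$ grows at a larger exponential rate than in $\mathbb{M}^n_{-1}$. At the opposite scale, Schoen \cite{Schoen} conjectured that ${\rm scal}_g<-n(n-1)$ at some point. For $n=3$ this follows from Perelman's work on the Ricci flow (see \cite[\S93]{KL}). Guth \cite{Guth} conjectured that the comparison holds at every scale:
\begin{equation}\label{conj}
\max_{x\in\widetilde M}{\rm V}_{\widetilde M}(x,r)>{\rm V}_{\mathbb{M}^n_{-1}}(r)\quad\text{for all}\quad r>0.
\end{equation}

Guth proved (\ref{conj}) for $r=1$ when $\vol(M,g)/\vol(M,g_0)$ is below a small dimensional constant. Other non-sharp versions were obtained by Karam \cite{Karam}, Balacheff and Karam \cite{BK} and Sabourau \cite{Sabourau}. Zhang \cite{Zhang} reached all $r\geq1$, again for a small volume ratio. Chodosh and Vikman \cite{CV} recently established the conjecture for $n=2$, by an argument which rests on the Uniformization Theorem.

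In this paper we prove the conjecture for $n=3$. The statements are collected in the next section.

\section{Main Results}

A closed hyperbolic manifold $(M,g_0)$ is understood to be connected and of constant curvature $-1$.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a closed hyperbolic $3$-manifold and let $g$ be a Riemannian metric on $M$. Suppose that
$$
\vol(M,g)<\vol(M,g_0).
$$
Then for every $r>0$ there is a point $x$ in the universal cover of $(M,g)$ with
$$
{\rm V}_{\widetilde M}(x,r)>{\rm V}_{\mathbb{M}^3_{-1}}(r).
$$
\end{theorem}

The place of the Uniformization Theorem is taken by our second result. It says that every conformal class contains a possibly degenerate metric $\sigma^{2/3}g$ which has the hyperbolic volume and satisfies the hyperbolic isoperimetric inequality on the universal cover. We denote by $I(V)$ the area of the sphere which bounds a ball of volume $V$ in $\mathbb{M}^3_{-1}$.

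\begin{theorem}\label{iso}
Let $(M,g_0)$ be a closed hyperbolic $3$-manifold and let $g$ be any Riemannian metric on $M$. Then there is a function $\sigma\geq0$ in $L^1(M)$ with $\int_M\sigma\dV_g=\vol(M,g_0)$ such that
\begin{equation}\label{sob}
\int_{\widetilde M}|\nabla p|\,\sigma^{2/3}\dV_g\geq I\Big(\int_{\widetilde M}p^{3/2}\sigma\dV_g\Big)
\end{equation}
for every compactly supported Lipschitz function $p:\widetilde M\to[0,1]$.
\end{theorem}

Applying Theorem \ref{main} to $k^2g$ and letting $k^3$ increase to $\vol(M,g_0)/\vol(M,g)$, we obtain an inequality of the form (\ref{BG}) with no hypothesis on the metric.

\begin{corollary}\label{cor}
For every Riemannian metric $g$ on a closed hyperbolic $3$-manifold $(M,g_0)$ and every $r>0$,
$$
\max_{x\in\widetilde M}{\rm V}_{\widetilde M}(x,r)\geq{\rm V}_{\mathbb{M}^3_\kappa}(r),\qquad \kappa=-\left(\frac{\vol(M,g_0)}{\vol(M,g)}\right)^{2/3}.
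$$
\end{corollary}

\begin{remark}
Corollary \ref{cor} is an equality for every $r$ when $g$ has constant curvature. We do not classify the cases of equality. Letting $r\to\infty$ gives the entropy inequality of \cite{BCG} for $n=3$. Letting $r\to0$ gives $\min{\rm scal}_g\leq6\kappa$, which is Schoen's conjecture for $n=3$. Neither result is used below, and the proof does not use the Ricci flow.
\end{remark}

\begin{remark}
As in \cite{Gimeno}, and earlier in Kleiner's isoperimetric inequality \cite{Kleiner}, the dimension enters through a formula of Gauss--Bonnet type. Here it is (\ref{GB}), which concerns the level surfaces of $|\nabla\psi|$ for a convex function $\psi$. We have no sharp substitute for it when $n\geq4$, and we do not prove (\ref{conj}) in those dimensions.
\end{remark}

\begin{remark}
The proof of Theorem \ref{iso} builds on two known ideas. One is Gromov's proof of the Euclidean isoperimetric inequality by transport to a ball \cite{Gromov}, with the convex potentials of Brenier \cite{Brenier}. Proposition \ref{potential} is a hyperbolic counterpart of it, and Serre's inequality \cite{Serre} is a dual form of the Euclidean statement. The other is the barycenter map of \cite{BCG}. We replace the Busemann functions in the barycenter by convex potentials adapted to the map itself, and we find the map by a fixed point argument.
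\end{remark}

\section{Proof of the Main Results}

We first construct convex functions on hyperbolic space with a large Hessian determinant (Proposition \ref{potential}). This gives Theorem \ref{iso}, from which we deduce Theorem \ref{main}.

Let $\Gamma$ be the deck group of $\widetilde M$. We write $\widetilde M$ for the universal cover with the metric $g$, and $\HH$ for the same manifold with the metric $g_0$. Functions and measures on $M$ are identified with their lifts. Unless a measure is shown, integrals are taken with respect to $d{\rm V}_g$ on $M$ and $\widetilde M$, and to $d{\rm V}_{g_0}$ on $\HH$. Put
$$
V(s)={\rm V}_{\mathbb{M}^3_{-1}}(s)=\pi(\sinh2s-2s),
$$
so that $I(V(s))=V'(s)=4\pi\sinh^2s$ and $I'(V(s))=2\coth s$. The function $I$ is increasing and concave, and $V^{2/3}\leq I(V)\leq C(V^{2/3}+V)$.

We will use twice the following form of the inequality of the means. Let $\nu_1,\nu_2$ be finite measures on a compact subset of a Riemannian manifold, at least one of them absolutely continuous. Let $f_1,f_2$ be the densities of their absolutely continuous parts. Then, for continuous $k\geq0$,
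\begin{equation}\label{inf}
3\int kf_1^{2/3}f_2^{1/3}=\inf_\phi\int k\,(2\phi^{-1}d\nu_1+\phi^2d\nu_2),
\end{equation}
where $\phi$ runs over the positive continuous functions. To see this, minimize pointwise over Borel functions, truncate, and apply Lusin's Theorem.

A convex function $\psi$ on $\HH$ is twice differentiable almost everywhere, in the sense that its subdifferential has a first order expansion (Alexandrov's Theorem, see \cite[Theorem 14.1]{Villani}). For a measurable function $m:\HH\to[0,1]$ with compact support put
$$
S(m,\psi)=3\int_\HH m^{2/3}(\det\Hess\psi)^{1/3}.
$$
This is concave in $\psi$. Fix $o\in\HH$, and let $\mathcal K$ be the set of convex $1$-Lipschitz functions on $\HH$ which vanish at $o$. It is convex, and compact for locally uniform convergence.

\begin{lemma}\label{usc}
Suppose that $\psi_k\to\psi$ in $\mathcal K$ and that $m_k\to m$ weakly, with $0\le m_k\le1$ and supports in a fixed compact set. Then $\limsup S(m_k,\psi_k)\leq S(m,\psi)$.
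\end{lemma}

\begin{proof}
Take normal coordinates $\xi$ on a small ball $B_{2\varrho}$ centered at $q$. The Christoffel symbols are $O(\varrho)$ there. For a suitable constant $C$, the functions $\hat\psi_k=\psi_k+C\varrho|\xi|^2$ are therefore convex in the Euclidean sense, with $D^2\hat\psi_k\geq\Hess\psi_k$. Let $\hat\psi$ be their limit. The Lebesgue measure of the subgradient image of a compact set is upper semicontinuous (see \cite[Chapter 1]{Gutierrez}), so
$$
\limsup_k\int_{B_\varrho}\det\Hess\psi_k\leq(1+O(\varrho))\,\big|\partial\hat\psi(\overline B_\varrho)\big|.
$$
In particular the measures $\det\Hess\psi_k\dV_{g_0}$ are locally bounded. If $\psi$ is twice differentiable at $q$, the right side is at most $(\det\Hess\psi(q)+o(1))|B_\varrho|$ as $\varrho\to0$. Hence the absolutely continuous part of any weak limit of these measures has density at most $\det\Hess\psi$. The Lemma follows, because (\ref{inf}) is an infimum of weakly continuous functionals.
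\end{proof}

\begin{proposition}\label{potential}
For every measurable $m:\HH\to[0,1]$ with compact support there is $\psi\in\mathcal K$ such that
$$
S(m,\psi)\geq I\Big(\int_\HH m\Big).
$$
\end{proposition}

\begin{proof}
By Lemma \ref{usc} we may assume that $m$ is smooth, not identically zero, and supported in the ball $B_\ell$ centered at $o$. Let $D>2\ell$ be large and put $\hat m=m+(1-m)/(DV(D))$. Consider the problem
\begin{equation}\label{MA}
\det\Hess\psi=\hat m\,(1+|\nabla\psi|^2)^{3/2}\ \text{ in }B_D,\qquad\psi=0\ \text{ on }\partial B_D.
\end{equation}
We use the following theorem of Guan \cite{Guan}. On a compact smooth domain of a Riemannian $n$-manifold, let $F(q,\nabla\psi)$ be smooth and positive, with $F^{1/n}$ convex in $\nabla\psi$. If $\det\Hess\psi=F$ has a smooth subsolution with positive definite Hessian, then it has a solution with the same boundary values which is smooth up to the boundary and has positive definite Hessian. In our case $2(\cosh d(o,\cdot)-\cosh D)$ is a subsolution. Let $\psi$ be the resulting solution of (\ref{MA}), and put $H=\Hess\psi$ and $e=\nabla\psi/|\nabla\psi|$.

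Let $\tau_0=|\psi(o)|/D$. By strict convexity $|\nabla\psi|>\tau_0$ on $\partial B_D$. Moreover $\nabla|\nabla\psi|=He\neq0$ away from the minimum point of $\psi$. So for $0<\tau\leq\tau_0$ the set $E_\tau=\{|\nabla\psi|<\tau\}$ is a smooth domain, relatively compact in $B_D$, with outer normal $He/|He|$. Put
$$
K(\tau)=\int_{E_\tau}\det H,\qquad Y(\tau)=\int_{E_\tau}\Delta\psi.
$$
We claim that
\begin{equation}\label{GB}
K'(\tau)=4\pi\tau^2+\tau Y(\tau).
\end{equation}

The Divergence Theorem gives $Y=\tau\int_{\partial E_\tau}H(e,e)/|He|$. By the coarea formula,
\begin{equation}\label{shell}
\frac{d}{d\tau}\int_{E_\tau}\big(\Delta\psi-H(e,e)\big)=Y'-\frac Y\tau=\tau\Big(\frac Y\tau\Big)'.
\end{equation}
Since the curvature is $-1$, the tensor $A=H-\psi\,{\rm Id}$ satisfies the Codazzi equation. Hence the cofactor tensor ${\rm cof}A$ and the tensor $({\rm tr}A){\rm Id}-A$ are divergence free. From ${\rm cof}H={\rm cof}A+\psi\,(({\rm tr}A){\rm Id}-A)+\psi^2{\rm Id}$ we obtain ${\rm div}\,{\rm cof}H=(\Delta\psi)\nabla\psi-H\nabla\psi$. Therefore
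$$
{\rm div}\big(({\rm cof}H)\nabla\psi\big)=3\det H+|\nabla\psi|^2\big(\Delta\psi-H(e,e)\big).
$$
The flux of this field through $\partial E_\tau$ is $\tau\int_{\partial E_\tau}\det H/|He|=\tau K'$. Integrating over $E_\tau$, differentiating, and using (\ref{shell}), we get $(\tau K'-3K)'=\tau^3(Y/\tau)'$. Thus $K'/\tau^2-Y/\tau$ is constant. As $\tau\to0$ we have $K\sim\frac43\pi\tau^3$ and $Y=O(\tau^3)$, so the constant is $4\pi$. This proves (\ref{GB}).

Now put
$$
\omega=\sqrt{1+\tau^2},\qquad U(\tau)=\int_{E_\tau}\hat m,\qquad Q(\tau)=3\int_{E_\tau}\hat m\sqrt{1+|\nabla\psi|^2}.
$$
Then $K'=\omega^3U'$ and $Q'=3\omega U'$. Also $Y\geq Q$, because $\Delta\psi\geq3(\det H)^{1/3}$ and $\hat m\leq1$. So (\ref{GB}) gives
$$
\Big(\frac Q\omega-2U\Big)'=U'-\frac{\tau Q}{\omega^3}\geq\frac{4\pi\tau^2}{\omega^3}.
$$
The functions $Q_0=4\pi\tau^3$ and $U_0=V({\rm arsinh}\,\tau)$ satisfy this relation with equality. Integrating, and using the concavity of $I$,
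$$
Q\geq Q_0+2\omega(U-U_0)=\tau\big(I(U_0)+I'(U_0)(U-U_0)\big)\geq\tau I(U).
$$
Take $\tau=\tau_0$. The inequality persists if $E_{\tau_0}$ is replaced by $E_{\tau_0}\cup B_\ell$ in the definitions of $Q$ and $U$, since $3\sqrt{1+|\nabla\psi|^2}\geq2\omega$ on the added set. As $\int_{B_D\setminus B_\ell}\hat m\leq1/D$, we obtain
\begin{equation}\label{almost}
3\int_{B_\ell}\hat m^{2/3}(\det H)^{1/3}\geq\tau_0I\Big(\int m\Big)-\frac3D\sqrt{1+\tau_0^2}.
\end{equation}

Let $\tau_1=\sup_{B_\ell}|\nabla\psi|$. Convexity gives $(D-\ell)\tau_1\leq\sup_{B_\ell}|\psi|\leq|\psi(o)|+\ell\tau_1$, that is, $\tau_0\geq(1-2\ell/D)\tau_1$. Moreover $\tau_1V'(\ell)\geq\int_{B_\ell}\Delta\psi\geq3\int m$, so $\tau_1$ is bounded below independently of $D$. The function
$$
q\longmapsto\min_{q'\in\overline B_\ell}\big(\psi(q')/\tau_1+d(q,q')\big)-\psi(o)/\tau_1
$$
belongs to $\mathcal K$, and on $B_\ell$ it differs from $\psi/\tau_1$ by a constant. Divide (\ref{almost}) by $\tau_1$, let $D\to\infty$, and apply Lemma \ref{usc}.
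\end{proof}

\subsection{Proof of Theorem \ref{iso}}
We recall the statement.

\begin{theorem*}
For every metric $g$ on $M$ there is $\sigma\geq0$ in $L^1(M)$, with integral $\vol(M,g_0)$, such that (\ref{sob}) holds for all compactly supported Lipschitz functions $p:\widetilde M\to[0,1]$.
\end{theorem*}

\begin{proof}
\emph{Step 1: reduction to finitely many functions.}
Let $p:\widetilde M\to[0,1]$ be smooth with compact support, and let $\phi$ be a positive continuous function on $\widetilde M$. For a measure $\nu$ on $M$ of mass $\vol(M,g_0)$ put
$$
\Phi_{p,\phi}(\nu)=\frac13\int_{\widetilde M}|\nabla p|\,(2\phi^{-1}d\nu+\phi^2d{\rm V}_g)-I\Big(\int_{\widetilde M}p^{3/2}d\nu\Big).
$$
Suppose that $\Phi_{p,\phi}(\nu)\geq0$ for all $(p,\phi)$, and let $\sigma$ be the density of the absolutely continuous part of $\nu$. By (\ref{inf}), $\int|\nabla p|\sigma^{2/3}\geq I(\int p^{3/2}d\nu)$. Taking for $p$ a cutoff function and using H\"older's inequality, we get $\nu(B_\varrho(x))\leq C\int_{B_{2\varrho}(x)}\sigma$ for all $x$ and all small $\varrho$. Averaging over $x$ and letting $\varrho\to0$ shows that $\nu$ is absolutely continuous. Hence (\ref{sob}) holds for smooth $p$, and by approximation for Lipschitz $p$.

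The functionals $\Phi_{p,\phi}$ are continuous on a weakly compact set of measures. So it suffices to fix finitely many pairs $(p_i,\phi_i)$, with functionals $\Phi_i$, and to find for each $\varepsilon>0$ a measure $\nu$ with
\begin{equation}\label{goal}
\min_i\Phi_i(\nu)\geq-C\varepsilon,
\end{equation}
where $C$ does not depend on $\varepsilon$.

\emph{Step 2: a barycenter map.}
Let $\alpha=(\alpha_i)$ be a probability vector and let $\psi=(\psi_i)$, with $\psi_i\in\mathcal K$. For $k=(i,\gamma)$ with $\gamma\in\Gamma$, write $\alpha_k=\alpha_i$, $p_k=p_i\circ\gamma$ and $\psi_k=\psi_i\circ\gamma$. Let $d_0$ be the distance of $g_0$. For $x\in\widetilde M$ let $G(x)\in\HH$ be the minimum point of
$$
\Psi_x(q)=\sum_k\alpha_kp_k(x)\psi_k(q)+\frac\varepsilon2d_0(q,x)^2.
$$
The function $\Psi_x$ is $\varepsilon$-strongly convex. The gradient of its last term is $-\varepsilon\exp_q^{-1}x$, and $\exp_q^{-1}$ is $1$-Lipschitz for $d_0$. So $\Psi_x-\Psi_{x'}$ has Lipschitz constant at most $Cd(x,x')$, and $G:\widetilde M\to\HH$ is Lipschitz. It is $\Gamma$-equivariant, it depends continuously on $(\alpha,\psi)$ in the uniform topology, and
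$$
d_0(G(x),x)\leq R:=\varepsilon^{-1}\max_i\sup\sum_\gamma p_i\circ\gamma.
$$
It covers a map of $M$ homotopic to the identity, so it is surjective.

Put $j=|\det dG|^{1/3}$ and $h_k=3(\det\Hess\psi_k)^{1/3}$. By the area formula, at almost every $x$ with $j(x)>0$ all the $\psi_k$ are twice differentiable at $G(x)$. Differentiating the relation $0\in\partial\Psi_x(G(x))$ at such a point gives
$$
\Hess\Psi_x\circ dG=-\sum_k\alpha_k\nabla\psi_k\otimes dp_k+O(\varepsilon),
$$
where the implied constant depends only on $g$ and $g_0$. The sum of the singular values of the right side is at most $\sum\alpha_k|\nabla p_k|+C\varepsilon$. That of the left side is at least $3j(\det\Hess\Psi_x)^{1/3}$. Minkowski's determinant inequality then yields
\begin{equation}\label{jac}
j\sum_k\alpha_kp_k\,(h_k\circ G)\leq\sum_k\alpha_k|\nabla p_k|+C\varepsilon\qquad\text{a.e. on }\{j>0\}.
\end{equation}

\emph{Step 3: the fixed point.}
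Let $\mathcal C$ be the set of $\Gamma$-invariant measures $\Pi$ on $\{(x,q)\in\widetilde M\times\HH:d_0(q,x)\leq R\}$ whose second marginal is $d{\rm V}_{g_0}$. It is convex and weakly compact. For $\Pi\in\mathcal C$ let $\nu$ be the first marginal, which has mass $\vol(M,g_0)$ on $M$. Let $m_i$ be the density of the second marginal of $p_i(x)^{3/2}\Pi$. Then $0\leq m_i\leq1$, the support of $m_i$ lies in a fixed compact set, and $\int m_i=\int p_i^{3/2}d\nu$.

To each triple $(\alpha,\psi,\Pi)$ we assign the set of triples $(\alpha',\psi',\Pi')$ such that
\begin{enumerate}
\item[(a)] $\alpha'$ is supported on the indices $i$ which minimize $\Phi_i(\nu)$;
\item[(b)] $S(m_i,\psi_i')\geq I(\int m_i)$ for every $i$;
\item[(c)] $\Pi'$ is supported on the graph of $G$.
\end{enumerate}
This set is convex. It is not empty, by Proposition \ref{potential} and because the surjection induced by $G$ on $M$ has a Borel section. By Lemma \ref{usc} the correspondence has a closed graph. On a compact convex subset of a locally convex space, every correspondence with a closed graph and nonempty convex values has a fixed point \cite{Glicksberg}. Let $(\alpha,\psi,\Pi)$ be one.

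By (c), $G_*\nu=d{\rm V}_{g_0}$. Since $G$ maps null sets and the set $\{j=0\}$ to null sets, $\nu$ has a density $\sigma$ which vanishes on $\{j=0\}$. By the area formula,
$$
m_i(q)=\sum_{G(x)=q}\frac{p_i^{3/2}\sigma}{j^3}(x),\qquad\text{hence}\qquad m_i(q)^{2/3}\leq\sum_{G(x)=q}\frac{p_i\sigma^{2/3}}{j^2}(x)
$$
for almost every $q$. A second use of the area formula gives
$$
S(m_i,\psi_i)\leq\int_{\widetilde M}j\,p_i\,(h_i\circ G)\,\sigma^{2/3}.
$$
Multiply (\ref{jac}) by $\sigma^{2/3}$ and integrate over $M$. The integral $\int_M\sigma^{2/3}$ is bounded by H\"older's inequality, so (b) gives
$$
\sum_i\alpha_iI\Big(\int p_i^{3/2}d\nu\Big)\leq\sum_i\alpha_i\int_{\widetilde M}|\nabla p_i|\sigma^{2/3}+C\varepsilon.
$$
By (\ref{inf}) this implies $\sum\alpha_i\Phi_i(\nu)\geq-C\varepsilon$, which by (a) is (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Inequality (\ref{sob}) controls volumes for the metric $\sigma^{2/3}g$, whereas Theorem \ref{main} is about $g$. To pass from one to the other we apply (\ref{sob}) to sets $\{x:d(z,x)<b(x)\}$ whose radius $b$ varies with $x$. The function $b$ will minimize a functional whose integrand is built in Lemma \ref{lagr}.

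We need some facts about hyperbolic balls. Put
$$
a=\frac V{V'},\qquad\mu=3a',\qquad\lambda=1-\mu,\qquad X=V^{1/3},\qquad N(\xi)=\frac{I(\xi^3)}{3\xi^2}.
$$
The function $N$ extends continuously to $0$, with $N(0)>0$.

\begin{lemma}\label{profile}
For $s>0$ we have $0<\lambda<1$ and $\frac13\lambda\mu<a\lambda'<\lambda\mu$. Moreover $N$ is increasing, $N(\xi)/\xi$ is decreasing, and
\begin{align}
N(yX)&\geq(\mu+\lambda y)N(X)\quad\text{for all }y\geq0,\label{tangent}\\
a\lambda^2&\leq\tfrac7{12}(s-3a).\label{alam}
\end{align}
\end{lemma}

\begin{proof}
From $a'=1-2a\coth s$ one finds $\lambda=\frac25s^2+O(s^4)$ and $a\lambda'=6a^2-\frac12\lambda(\lambda+2)$. So $\varpi=a\lambda'/(\lambda\mu)$ tends to $\frac23$ as $s\to0$, and it satisfies
$$
a\varpi'=\tfrac13(\lambda+2)-\tfrac13(1+5\lambda)\varpi-(1-2\lambda)\varpi^2.
$$
The right side equals $\frac49$ at $\varpi=\frac13$ and $-\frac23\mu$ at $\varpi=1$. Together with $a\lambda'=\varpi\lambda\mu$, this keeps $(\lambda,\varpi)$ in $(0,1)\times(\frac13,1)$.

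Next, $XN'(X)/N(X)=\lambda$ and $X^2N''(X)/N(X)=3a\lambda'-\lambda\mu>0$. This gives the two monotonicity statements, and (\ref{tangent}) is the tangent line inequality. Finally, $(a\lambda^2)'\leq\frac73\mu\lambda^2\leq\frac7{12}\lambda$ and $(s-3a)'=\lambda$.
\end{proof}

Fix $r>0$. For $0<s\leq r$ and $J>0$ put
$$
v(s,J)=V(s)\left(\frac J{a(s)V(s)}\right)^{3/4}.
$$
In the next Lemma $\sigma\geq0$ is a real parameter and $h$ is a vector.

\begin{lemma}\label{lagr}
There are functions $c(\sigma)$ and $L=L_0(\sigma,s,J)+L_1(\sigma,s,J)|h|^2$, Borel in $\sigma$ and $C^1$ in $(s,J)$, with the following properties. They vanish for $\sigma=0$. For $\sigma>0$ we have $c>0$ and $L_0,L_1\geq0$, and for $|h|\leq1$, with $w=\partial_JL$:
\begin{enumerate}
\item[(i)] $L$ is concave in $J$ and $vw\geq\sigma^{2/3}$. For $s$ bounded away from $0$ we have $c+L\leq C(1+\sigma)(1+J^{3/4})$. If also $J$ is bounded above, then $vw+|\partial_sL|\leq C(1+\sigma)$.
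\item[(ii)] For every unit vector $e$,
$$vw+2L_1\,\partial_Jv\,\langle h,h-e\rangle\geq\sigma^{2/3}\max\{|h-e|,\tfrac12\}.$$
\item[(iii)] We have
$$Jw\,I(\sigma/w)+V(s)\,\partial_sL\geq cv\qquad\text{and}\qquad Jw\,I(\sigma/w)\geq\frac{N(0)}{N(X(s))}\,cv.$$
\item[(iv)] $L_0(\sigma,r,J)-J/V(r)\leq rc-\frac13(r-3a(r))(\sigma-1)$.
\end{enumerate}
\end{lemma}

Note that (iv) also holds for $\sigma=0$.

\begin{proof}
\emph{Step 1: the construction.} Put
$$
t=\sigma^{1/9},\qquad u=t^3,\qquad y=t\left(\frac J{aV}\right)^{1/4},
$$
$$
\bar\lambda=1-\frac{3a(r)}r,\qquad T=\max\{1,t/2\},\qquad\zeta=1+\bar\lambda(T-1).
$$
Since $\bar\lambda$ is the mean of $\lambda$ on $[0,r]$, we have $0<\bar\lambda<\lambda(r)$. We define
$$
c=t^8\zeta,\qquad L=t^5\big(4aF+\Lambda\,(s-3a)\big),\qquad F=f(s,y)+\tfrac16|h|^2\beta(s,y),
$$
where $\Lambda$, $f$ and $\beta$ are chosen as follows.

If $u\leq1.8$, so that $\zeta=1$, take $\Lambda=1$ and
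$$
f=y-\tfrac13\lambda^2(1-y)_+^3+\tfrac1{12}\lambda^2(y-1)_+^3,\qquad\beta=\mu y+\lambda\beta_1,\qquad\beta_1=1-(1-\tfrac32y)_+^2.
$$
If $u>1.8$, take $\Lambda=1.18\,\zeta^4$ and
$$
f=y+(\zeta^3-1)\int_0^y\chi\Big(\frac{\eta X(s)}{TX(r)}\Big)d\eta,\qquad\beta=y.
$$
Here $\chi$ is continuous and nonincreasing, equal to $1$ on $[0,\frac32]$ and to $0$ on $[2,\infty)$. By (\ref{alam}), $L_0\geq0$ in both cases.

Direct computation gives $v=Vy^3/t^3$ and
$$
vw=t^6F_y,\qquad2L_1\partial_Jv=t^6\frac\beta y,\qquad Jw\,I(\sigma/w)=t^8v\,\mathcal N,\qquad\partial_sL=t^5(\mathcal DF+\lambda\Lambda),
$$
where
$$
\mathcal N=\frac{F_y^{1/3}N\big(yX/F_y^{1/3}\big)}{N(X)},\qquad\mathcal DF=4a'F-(1+a')yF_y+4aF_s.
$$

\emph{Step 2: proof of} (i) \emph{and} (ii).
In both cases $F_y\geq f_y\geq1$, and $F_y/y^3$ is decreasing in $y$. This gives the first two assertions of (i). The bounds follow from the formulas and from $\zeta\leq1+t$.

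For (ii), put $\ell=|h-e|$ and $k=\beta/y$. Since $\langle h,h-e\rangle\geq\ell^2-\ell$, it is enough to show that $f_y+k(\ell^2-\ell)\geq\max\{\ell,\frac12\}$. This holds as soon as
$$
f_y\geq\frac{(1+k)^2}{4k}=1+\frac{(k-1)^2}{4k}.
$$
If $u>1.8$, then $k=1$. Suppose $u\leq1.8$. For $y\leq1$ we have $0\leq k-1\leq2\lambda(1-y)$ and $f_y=1+\lambda^2(1-y)^2$. For $y\geq1$ we have $1-k=\lambda(y-1)/y$, $k\geq1/y$ and $f_y=1+\frac14\lambda^2(y-1)^2$. So the condition holds in every case.

\emph{Step 3: proof of} (iii) \emph{for $u\leq1.8$.}
For every $u$, the first inequality of (iii) is equivalent to
$$
\mathcal Q:=y^3(\mathcal N-\zeta)+\mathcal DF+\lambda\Lambda\geq0,
$$
and the second one to $\mathcal N\geq\zeta N(0)/N(X)$. The latter holds whenever $F_y\geq\zeta^3$. In that case (\ref{tangent}) also gives $\mathcal N\geq\mu\zeta+\lambda y$.

Let now $u\leq1.8$. Since $\mathcal Dy=-\lambda y$,
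$$
\mathcal Q\geq\lambda(y-1)^2(1+y+y^2)+\mathcal D(f-y)+\tfrac16|h|^2\mathcal D\beta.
$$
Write $f-y=\lambda^2E(y)$. Then
\begin{align*}
\mathcal D(f-y)&=4(a\lambda^2)'E-(1+a')\lambda^2yE',\\
\mathcal D\beta&=\lambda\mu(\tfrac43\beta_1-y)-(1+a')\lambda y\beta_1'+4a\lambda'(\beta_1-y).
\end{align*}
By Lemma \ref{profile} and its proof, $0\leq4(a\lambda^2)'\leq\frac73\lambda$, $1+a'\leq\frac43$ and $(1+a')\lambda\leq1$.

For $y\leq1$ we have $\beta_1\geq y$ and $\beta_1'=3(1-\frac32y)_+\leq\frac{27}8(1-y)^2$. Hence
$$
\mathcal Q\geq\lambda(1-y)^2\Big(1+y+y^2-\tfrac79(1-y)-y-\tfrac34y\Big)\geq0.
$$
For $y=1+\xi$ with $\xi\geq0$, the first two terms add up to at least $\lambda\xi^2(1+\xi)(3-\frac13\lambda)\geq3\lambda\mu\xi^2(1+\xi)$. Also $\mathcal D\beta\geq\lambda\mu(\frac13-5\xi)$. So it is enough to check that $18\xi^2(1+\xi)-5\xi+\frac13\geq0$. As $\xi(\xi-\frac18)^2\geq0$, this expression is at least $\frac{45}2\xi^2-\frac{169}{32}\xi+\frac13$, whose discriminant is negative.

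\emph{Step 4: proof of} (iii) \emph{for $u>1.8$.}
Here $3af_s=yf_y-f$, so
$$
\mathcal DF=-\lambda\big(\tfrac43f-\tfrac13yf_y+\tfrac16|h|^2y\big).
$$
Suppose first that $yX\leq\frac32TX(r)$. Then $f=\zeta^3y$ and $F_y\geq\zeta^3$. With $\eta=y/\zeta$,
$$
\mathcal Q\geq\lambda\zeta^4\big(\eta^4-\eta^3-\tfrac76\eta+1.18\big)\geq\lambda\zeta^4\big((\eta-1)^2-\tfrac16\eta+0.18\big)\geq0.
$$
Suppose next that $yX\geq\frac32TX(r)$, so that $y\geq\frac32T$. Using $F_y\geq1$, and then (\ref{tangent}) at $s=r$,
$$
\mathcal N\geq\frac{N(yX)}{N(X(r))}\geq1+\lambda(r)(\tfrac32T-1)\geq\zeta+\tfrac12\lambda T.
$$
This gives the second inequality of (iii). Since $f\leq\zeta^3y$, it also gives
$$
\mathcal Q\geq\lambda\big(\tfrac12Ty^3-\tfrac43\zeta^3y+\zeta^4\big).
$$
For $\zeta\leq T$ and $y\geq\frac32T$ the bracket decreases with $\zeta$ and increases with $y$. So it is at least $\frac{11}{16}T^4$.

\emph{Step 5: proof of} (iv).
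All functions of $s$ are now evaluated at $s=r$. Put
$$
\vartheta(u)=u-1-\tfrac13\big(u^{4/3}-u^{-5/3}\big),\qquad\Theta=\sup_{y>0}\big(4f-y^4/u^3\big)-3u.
$$
Since $J/V=at^5y^4/u^3$ and $r-3a=r\bar\lambda$, (iv) is equivalent to
\begin{equation}\label{terminal}
\Lambda+\frac{a\Theta}{r\bar\lambda}\leq1+\vartheta(u)+u(T-1).
\end{equation}
Note that $\sup_y(4y-y^4/u^3)=3u$. We have $\vartheta(1)=\vartheta'(1)=0$ and $\vartheta''=\frac4{27}u^{-11/3}(10-u^3)$, which is decreasing on $[1,1.8]$. Also $\vartheta(1.8)=0.195\ldots$ and $\vartheta(8)>1$. It follows that
$$
\vartheta\geq0\ \text{ on }(0,1],\qquad\vartheta\geq0.3\,(u-1)^2\ \text{ on }[1,1.8],\qquad\vartheta\geq0.19\ \text{ on }[1.8,8].
$$

Let $u\leq1.8$. The supremum in $\Theta$ is attained at the unique $y$ with $f_y/y^3=u^{-3}$. If $u\leq1$, then $y\leq1$ and $\Theta\leq0$, which gives (\ref{terminal}). If $u>1$, then $y=1+\xi$ with $0<\xi<1$, because $\frac5{32}<1.8^{-3}$. Moreover $y\leq u(1+\xi^2/12)\leq u+0.15\,\xi$, so $\xi\leq(u-1)/0.85$. As $\Theta\leq\frac13\lambda^2\xi^3$, inequality (\ref{alam}) gives
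$$
\frac{a\Theta}{r\bar\lambda}\leq\tfrac7{36}\xi^3\leq\tfrac13(u-1)^3\leq\vartheta(u).
$$

If $1.8<u\leq8$, then $T=\zeta=1$ and $\Theta=0$, so (\ref{terminal}) follows from $\vartheta\geq0.19$.

If $u>8$, then $T=t/2$, and the right side of (\ref{terminal}) is at least $\frac16t^4=\frac83T^4$. We have $\Theta\leq8T(\zeta^3-1)$, and $\zeta^k-1\leq\bar\lambda(T^k-1)$ for $k\geq1$ by convexity. So the left side is at most
$$
1.18\,(1-\bar\lambda+\bar\lambda T^4)+\tfrac83(1-\bar\lambda)(T^4-1)\leq\tfrac83T^4.\qedhere
$$
\end{proof}

We can now prove the main Theorem.

\begin{theorem*}
If $\vol(M,g)<\vol(M,g_0)$, then $\max_x{\rm V}_{\widetilde M}(x,r)>V(r)$ for every $r>0$.
\end{theorem*}

\begin{proof}
Suppose that ${\rm V}_{\widetilde M}(x,r)\leq V(r)$ for all $x$. Let $\sigma$ be the function of Theorem \ref{iso}. From now on $c$ and $L$ are evaluated at $\sigma(x)$, and $wI(\sigma/w)$ is read as $0$ where $\sigma=0$. The number
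$$
\epsilon_0=\tfrac13(r-3a(r))\int_M(\sigma-1)
$$
is positive by hypothesis. Choose $\theta\in(0,1)$ and $\ell>0$ such that
\begin{equation}\label{choice}
\big((1-\theta)r+2\ell\big)\int_Mc<\epsilon_0.
\end{equation}
Choose $s_0\in(0,r)$ with $\theta_0:=N(0)/N(X(s_0))>\theta$. Let $Z\subset\widetilde M$ be the preimage of a finite $\ell$-dense subset of $M$, and let $z_1,\dots,z_k$ represent its $\Gamma$-orbits.

Let $0<\delta<\min\{\ell,1\}$. Below, the constants $C$ do not depend on $\delta$, and $o(1)$ refers to $\delta\to0$. Let $\varphi(\xi)$ be $0$ for $\xi\leq0$, $\sin^2(\pi\xi/2\delta)$ for $0\leq\xi\leq\delta$, and $1$ for $\xi\geq\delta$. Then $\varphi-\varphi^{3/2}\leq\delta\varphi'$.

\emph{Step 1: the functional.}
Let $b\leq r$ be a $1$-Lipschitz function on $M$. Let $\alpha\in[0,\infty)^k$, regarded as a $\Gamma$-invariant function on $Z$. With $d_z=d(z,\cdot)$, put
$$
p_z=\varphi(b-d_z),\qquad J=\delta+\sum_{z\in Z}\alpha_zp_z,\qquad P=\sum_{z\in Z}\alpha_z\varphi'(b-d_z).
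$$
The functions $J$ and $P$ descend to $M$. For $s\in[s_0,r]$ define
\begin{align*}
\mathcal G(b,s)&=\max_\alpha\Big(\int_ML(\sigma,s,J,\nabla b)-\sum_{i=1}^k\big(\alpha_i-\delta\sqrt{\alpha_i}\big)\Big),\\
\mathcal H(b,s)&=\mathcal G(b,s)-\theta\int_Mc\,b.
\end{align*}
By (i) and strict concavity, the maximum is attained at a unique $\alpha$, and $0<\alpha_i\leq C$. In particular $J\leq C$ for this $\alpha$. Clearly $\mathcal G\geq0$. Differentiating in $\alpha_i$ gives
\begin{equation}\label{mass}
\int_{\widetilde M}p_{z_i}w<1.
\end{equation}

If $b\equiv r$, our assumption on the balls gives $\int_MJ\leq\delta\,\vol(M,g)+V(r)\sum\alpha_i$. So by (iv),
\begin{equation}\label{upper}
\mathcal H(r,r)\leq(1-\theta)r\int_Mc-\epsilon_0+o(1).
\end{equation}

Since $L$ is convex in $\nabla b$, the functional $\mathcal H$ is lower semicontinuous for uniform convergence. It tends to $+\infty$ as $\min b\to-\infty$. Hence it attains its minimum. Let $(b,s)$ be a minimizer, let $\alpha$ be the corresponding maximizer, and let $v=v(s,J)$.

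\emph{Step 2: the first variation.}
The function $v$ is positive and Lipschitz on $M$, and
$$
\nabla v=\partial_Jv\sum_z\alpha_z\varphi'(b-d_z)(\nabla b-\nabla d_z).
$$
For small $\varepsilon>0$ the gradient of $b-\varepsilon v$ is thus a convex combination of $\nabla b$ and the unit vectors $\nabla d_z$. So $b-\varepsilon v$ is $1$-Lipschitz. Put $\dot s=V(s)$ if $s>s_0$, and $\dot s=0$ if $s=s_0$. Then $(b-\varepsilon v,s-\varepsilon\dot s)$ is a competitor.

The maximizer $\alpha$ is unique, so the derivative of $\mathcal G$ at $\varepsilon=0$ can be computed with $\alpha$ fixed. Minimality gives
$$
\int_M\sum_z\alpha_z\varphi'(b-d_z)\Big(vw+2L_1\partial_Jv\,\langle\nabla b,\nabla b-\nabla d_z\rangle\Big)+\dot s\int_M\partial_sL\leq\theta\int_Mcv.
$$
By (i) and (ii), this implies both $\int_M\sigma^{2/3}P\leq C$ and
\begin{equation}\label{variation}
\sum_i\alpha_i\int_{\widetilde M}|\nabla p_{z_i}|\sigma^{2/3}+\dot s\int_M\partial_sL\leq\theta\int_Mcv.
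\end{equation}

\emph{Step 3: the isoperimetric inequality.}
Let $p=p_{z_i}$. By (\ref{mass}) the measure $pw\dV_g$ has mass less than $1$. Since $I$ is concave and $I(0)=0$, inequality (\ref{sob}) and Jensen's inequality give
$$
\int|\nabla p|\sigma^{2/3}\geq I\Big(\int p^{3/2}\sigma\Big)\geq\int pw\,I\big(p^{1/2}\sigma/w\big)\geq\int p^{3/2}w\,I(\sigma/w).
$$
So the first term of (\ref{variation}) is at least $\int_M(J-J')\,wI(\sigma/w)$, where
$$
J'=\delta+\sum_z\alpha_z(p_z-p_z^{3/2})\leq\min\{J,\delta+\delta P\}.
$$
By (i), $w\leq C(1+\sigma)J^{-3/4}$, and therefore
$$
J'\,wI(\sigma/w)\leq CJ'(\sigma+\sigma^{2/3}w^{1/3})\leq C(1+\sigma)J'^{\,3/4}.
$$
The function $J'$ is bounded, and it tends to $0$ in measure on $\{\sigma>0\}$ because $\int_M\sigma^{2/3}P\leq C$. Hence $\int_MJ'wI(\sigma/w)=o(1)$, and (\ref{variation}) becomes
$$
\int_M\big(Jw\,I(\sigma/w)+\dot s\,\partial_sL\big)\leq\theta\int_Mcv+o(1).
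$$
By (iii) the left side is at least $\theta_0\int_Mcv$, whether $s>s_0$ or $s=s_0$. As $\theta_0>\theta$,
$$
\int_Mcv=o(1).
$$

\emph{Step 4: the conclusion.}
Let $A=\{b>2\ell\}\subset M$. Over each point of $A$ some $p_z$ equals $1$. So (i) and (\ref{mass}) give $\int_A\sigma^{2/3}/v\leq\int_Aw\leq k$. By the Cauchy--Schwarz inequality,
$$
\Big(\int_Ac^{1/2}\sigma^{1/3}\Big)^2\leq k\int_Mcv=o(1).
$$
The function $c$ is integrable and vanishes where $\sigma$ does, so $\int_Ac=o(1)$. Since $\mathcal G\geq0$ and $b\leq r$,
$$
\mathcal H(r,r)\geq\mathcal H(b,s)\geq-2\ell\int_Mc-o(1).
$$
For small $\delta$ this contradicts (\ref{choice}) and (\ref{upper}).
\end{proof}

\end{document}
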